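\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Pos}{\N[v^{\pm1}]}
\newcommand{\T}{\mathcal{T}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\OG}{\mathcal{O}_q(G(m,n))}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\title{A least positive basis for quantum cluster algebras\\ and quantum Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The quantum Grassmannian, like many other quantum cluster algebras, has two distinguished bases with positive structure constants. One is the dual canonical basis of Lusztig and Kashiwara. The other is the theta basis of Gross, Hacking, Keel and Kontsevich, as quantized by Davison and Mandel. Both contain the cluster monomials, but in general they differ.

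We prove that the theta basis is the least basis of this kind. In a skew-symmetric quantum cluster algebra of any rank whose $g$-vectors are not confined to a half-space, every pointed basis that has positive structure constants and contains the cluster monomials expands in theta functions with nonnegative coefficients. Each coefficient is itself a structure constant. In particular, this holds for the dual canonical basis of every quantum unipotent subgroup of symmetric Kac--Moody type. For the quantum Grassmannian we characterize the theta basis using only positivity and quasi-commuting minors, and we deduce that it is permuted by the dihedral groupoid of Allman and Grabowski.
\end{abstract}

\section{Introduction}

The Grassmannian $G(m,n)$ carries a totally nonnegative part, a cluster structure and a quantization $\OG$, and all three single out the dihedral subgroup of $S_n$ generated by the cycle $c=(1\,2\,\cdots\,n)$ and the longest element $w_0$. In the quantum setting this symmetry was constructed, in the form of a groupoid, by Allman and Grabowski (\cite{AG}), building on work of Launois and Lenagan (\cite{LL}). Among their motivations were the quasi-commuting families of minors of Leclerc and Zelevinsky (\cite{LZ}) and the quantum cluster structure on $\OG$, which has since been established by Grabowski and Launois (\cite{GL}). Behind both topics lies the problem for which cluster algebras were invented, that of describing the dual canonical basis.

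Part of this problem is solved. Kang, Kashiwara, Kim and Oh (\cite{KKKO}) have shown that the cluster monomials belong to the dual canonical basis. Outside finite type, however, these do not span. Cluster theory has its own way of completing them to a basis, by the theta functions of Gross, Hacking, Keel and Kontsevich (\cite{GHKK}), which Davison and Mandel (\cite{DM}) have quantized. The two bases both have positive structure constants, but they are built by unrelated methods and they differ already for the Kronecker quiver. Examples suggest that dual canonical basis elements should be nonnegative combinations of theta functions; see \cite{LLRZ} for the comparison in rank two and \cite[Section~7]{Qin} for a general discussion.

Positivity of Laurent expansions does not settle this. Fock and Goncharov (\cite{FG}) proposed that a canonical basis should consist of the indecomposable elements among those that are positive in every cluster, but Lee, Li and Zelevinsky (\cite{LLZ}) found that these need not be linearly independent. Mandel (\cite{Mandel}) repaired the proposal by requiring positivity in every chart of the scattering diagram, and the quantum version is in \cite{DM}. Many of these charts correspond to no cluster, so there are no cluster monomials with which to reach them. For skein algebras there is an encouraging precedent. L\^e (\cite{Le}) and L\^e, Thurston and Yu (\cite{LTY}) showed that the Chebyshev polynomials bound from below the sequences of polynomials giving positive bases, and Mandel and Qin (\cite{MQ}) identified the corresponding bracelets with theta functions.

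Our main result, Theorem~\ref{thm:main}, is that positivity of the structure constants forces positivity in all of the charts. Consider a skew-symmetric quantum cluster algebra whose $g$-vectors are not contained in a half-space; for example, it suffices that there be a reddening sequence. Let $(b_g)$ be any pointed basis that contains the cluster monomials and has structure constants in $\Pos$, where $v$ is the quantum parameter. We prove that
\[ b_g=\vartheta_g+\sum_{f\neq g}a_{g,f}\,\vartheta_f\qquad\text{with all } a_{g,f}\in\Pos . \]
Moreover $a_{g,f}$ is, up to a power of $v$, the coefficient of $b_{f+h}$ in $b_gb_h$ for suitable large $h$. So among these bases there is a least one, it is the theta basis, and it can be computed from the multiplication table of any of the others.

For the dual canonical basis this gives the expected positivity in every symmetric Kac--Moody type, and identifies the coefficients as graded composition multiplicities for quiver Hecke algebras. For $\OG$ it gives a description of the theta basis that mentions no seed, from which dihedral invariance follows. The action of $c$ on the classical theta basis was found by Shen and Weng (\cite{SW}). The action of $w_0$, which reverses quivers, was asked about by Hopkins (\cite{Hopkins}).

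The proof starts from an observation of Hernandez and Leclerc (\cite{HL}): multiplying by a large cluster monomial turns Laurent coefficients into structure constants. We show that in an arbitrary chart the basis elements of large generic degree are monomials to any prescribed order, so that they can play the same role. The quantum parameter is essential to our argument. It spreads each error term over an interval of powers of $v$, and by reordering the factors of a product we can open a gap at any point of that interval.

Sections~\ref{ss:defns} and \ref{ss:atlas} collect what we need about quantum cluster algebras and theta functions, and the main theorem is proved in Sections~\ref{ss:stable}--\ref{ss:main}. It is applied to dual canonical bases in Section~\ref{s:dcb} and to the quantum Grassmannian in Section~\ref{s:grass}. Section~\ref{s:classical} treats the classical limit.

\section{A lower bound for positive bases}\label{s:main}

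\subsection{Definitions and background}\label{ss:defns}

Our base field is $\K=\mathbb{Q}(v)$. For $a,b\in\K$ we write $a\leq b$ if $b-a\in\Pos$. Note that if $0\leq a\leq b$, then every power of $v$ occurring in $a$ also occurs in $b$.

Let $M=\Z^r$, with standard basis $e_1,\ldots,e_r$, and let $M_\R=M\otimes\R$. Fix a set $J\subseteq\{1,\ldots,r\}$ of mutable indices, the others being frozen. A quantum seed in the sense of Berenstein and Zelevinsky (\cite{BZ}) is given by a skew-symmetric integral form $\Lambda$ on $M$ and an exchange matrix $\tilde B\colon\Z^J\to M$ that are compatible. Writing $\hat\alpha=\tilde B\alpha$, this means that there are positive integers $d_j$ with
\begin{equation}\label{eq:compatible}
\Lambda(\hat\alpha,g)=\ip{\alpha}{g}:=\sum_{j\in J}d_j\alpha_jg_j\qquad(\alpha\in\Z^J,\ g\in M).
\end{equation}
In particular $\tilde B$ is injective. We assume that the seed is skew-symmetric, by which we mean that the $d_j$ are all equal. For $\alpha\in\N^J$ we put $|\alpha|=\sum_j\alpha_j$, and $\alpha^\perp\subseteq M_\R$ denotes the kernel of $\ip{\alpha}{-}$.

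The quantum torus $\T$ has $\K$-basis $X^g$ ($g\in M$) and product $X^gX^h=v^{\Lambda(g,h)}X^{g+h}$. Let $\widehat\T_g$ be the space of formal series
\[ \sum_{\alpha\in\N^J}\lambda_\alpha X^{g+\hat\alpha}\qquad(\lambda_\alpha\in\K), \]
and let $\widehat\T$ be the sum of these spaces, which is an algebra containing $\T$. Such a series is \emph{pointed of degree $g$} if $\lambda_0=1$. For $F,F'\in\widehat\T_g$ we write $F\equiv_kF'$ if their coefficients agree whenever $|\alpha|\leq k$. By \eqref{eq:compatible}, a frozen variable commutes with any pointed element up to a power of $v$.

Suppose that we are given a pointed element $b_g$ of degree $g$ for each $g\in M$. By induction on $|\alpha|$, every element of $\widehat\T_g$ is uniquely a possibly infinite combination of the $b_{g+\hat\alpha}$. We call $(b_g)$ a \emph{pointed basis} and define its structure constants by
\begin{equation}\label{eq:product}
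b_gb_h=v^{\Lambda(g,h)}\sum_{\alpha\in\N^J}\mu(g,h;\alpha)\,b_{g+h+\hat\alpha},\qquad \mu(g,h;0)=1 .
\end{equation}

\begin{defn}
A pointed basis is \emph{positive} if $\mu(g,h;\alpha)\geq0$ for all $g$, $h$ and $\alpha$.
\end{defn}

In this section the frozen variables may have negative exponents in a cluster monomial. Cluster monomials are pointed, their degrees being their $g$-vectors, and the degrees coming from one seed are the lattice points of a full-dimensional cone (\cite{GHKK},\cite{DM}). For the initial seed this cone is given by $g_j\geq0$ for $j\in J$. We call a seed \emph{opposite} if its cone is given by $g_j\leq 0$ for $j\in J$. A reddening sequence ends at such a seed.

\subsection{Charts and theta functions}\label{ss:atlas}

A point $\xi\in M_\R$ is \emph{generic} if it lies on no $\alpha^\perp$ with $0\neq\alpha\in\N^J$. A \emph{$k$-chamber} is a connected component of the complement of the finitely many hyperplanes $\alpha^\perp$ with $\alpha\in\N^J$ and $0<|\alpha|\leq k$. It is an open convex cone.

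Attached to the seed is a consistent quantum scattering diagram (\cite{DM}). Each wall lies in $\beta^\perp$ for a primitive $\beta\in\N^J$, and crossing it acts on $\widehat\T$ as conjugation by a power series in $X^{\hat\beta}$ with constant term $1$. For generic $\xi$, let $\iota_\xi$ be the path-ordered product from the cone of the initial seed to $\xi$. We think of $\iota_\xi(F)$ as the expansion of $F$ in the chart at $\xi$. The description of the walls gives the following properties.
\begin{enumerate}[(S1)]
\item $\iota_\xi$ is an algebra automorphism of $\widehat\T$ that respects infinite sums, and $\iota_\xi(X^g)$ is pointed of degree $g$.
\item If $\xi$ and $\xi'$ lie in the same $k$-chamber, then $\iota_\xi(F)\equiv_k\iota_{\xi'}(F)$ for all $F\in\widehat\T_g$.
\item If $\xi$ and $\xi'$ lie in $k$-chambers having a common facet in $\beta^\perp$, with $\beta\in\N^J$ primitive, then $\iota_\xi\iota_{\xi'}^{-1}(X^g)\equiv_k\sum_{i\geq0}\kappa_iX^{g+i\hat\beta}$ for some $\kappa_i\in\K$ depending on $g$.
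\end{enumerate}
The theta functions $(\vartheta_g)$ form a pointed basis, and $\iota_\xi(\vartheta_g)$ is the sum of the final monomials of the broken lines that have initial exponent $g$ and end at $\xi$. We need only one consequence of this, which is familiar from \cite[Section~6]{GHKK} and \cite{Mandel}.
\begin{enumerate}
\item[(S4)] If $0<|\alpha|\leq k$ and $g+\hat\alpha$ lies in the closure of the $k$-chamber containing $\xi$, then $X^{g+\hat\alpha}$ does not occur in $\iota_\xi(\vartheta_g)$.
\end{enumerate}
Indeed, a broken line contributing this monomial would have to bend, and could do so only on hyperplanes $\beta^\perp$ with $|\beta|\leq k$. Its last bend would lie on the ray $\xi+\R_{\geq0}(g+\hat\alpha)$, but this ray stays inside the $k$-chamber.

We also use the main results of Davison and Mandel.

\begin{thm}[\cite{DM}]\label{thm:DM}
The theta functions form a positive pointed basis containing all cluster monomials, and their coefficients in every chart lie in $\Pos$. At $v=1$ they specialise to the theta functions of \cite{GHKK}. \qed
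\end{thm}

\subsection{Stable structure constants}\label{ss:stable}

Fix a positive pointed basis $(b_g)$. For a $k$-chamber $C$ and $|\alpha|\leq k$, let $\lambda_C(g,\alpha)$ be the coefficient of $X^{g+\hat\alpha}$ in $\iota_\xi(b_g)$, for generic $\xi\in C$. This does not depend on $\xi$, by (S2), and $\lambda_C(g,0)=1$. Applying $\iota_\xi$ to \eqref{eq:product} and comparing coefficients of $X^{g+h+\hat\alpha}$, we obtain
\begin{multline}\label{eq:master}
\sum_{\beta+\gamma=\alpha}v^{\Lambda(g+\hat\beta,\,h+\hat\gamma)-\Lambda(g,h)}\,\lambda_C(g,\beta)\,\lambda_C(h,\gamma)\\
=\sum_{\beta+\gamma=\alpha}\mu(g,h;\beta)\,\lambda_C(g+h+\hat\beta,\gamma).
\end{multline}

Let $U\subseteq M_\R$ be a nonempty open cone. We say that a statement holds for \emph{almost all} $g\in U$ if, for every closed cone $\Sigma\subseteq U\cup\{0\}$, it fails for only finitely many $g\in\Sigma\cap M$. In that case it also holds at $g+f$ for almost all $g\in U$, for any fixed $f\in M$. This is because $\Sigma\setminus\{0\}$ lies in the interior of a larger closed cone contained in $U\cup\{0\}$.

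\begin{defn}
The basis $(b_g)$ is \emph{$k$-stable} if, for every $k$-chamber $C$ and every $\alpha$ with $0<|\alpha|\leq k$, we have $\lambda_C(g,\alpha)=0$ for almost all $g\in C$.
\end{defn}

\begin{lem}\label{lem:stable}
Suppose that $(b_g)$ is $k$-stable. Let $C$ be a $k$-chamber, let $|\alpha|\leq k$ and let $g\in M$ be arbitrary. Then
\[ \lambda_C(g,\alpha)=v^{-\ip{\alpha}{h}}\mu(g,h;\alpha)\qquad\text{for almost all } h\in C. \]
In particular $\lambda_C(g,\alpha)\geq0$.
\end{lem}

\begin{proof}
For almost all $h\in C$, the factors $\lambda_C(h,\gamma)$ and $\lambda_C(g+h+\hat\beta,\gamma)$ in \eqref{eq:master} vanish whenever $\gamma\neq0$. What remains is $v^{\Lambda(\hat\alpha,h)}\lambda_C(g,\alpha)=\mu(g,h;\alpha)$, and we apply \eqref{eq:compatible}.
\end{proof}

\subsection{Passing between chambers}\label{ss:cross}

We shall prove stability by induction. In this subsection we take $k\geq1$, assume that $(b_g)$ is $(k-1)$-stable, and fix $\alpha\in\N^J$ with $|\alpha|=k$. Every $k$-chamber $C$ is contained in a $(k-1)$-chamber, so Lemma~\ref{lem:stable} gives
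\begin{equation}\label{eq:lower}
\lambda_C(g,\gamma)\geq0\qquad\text{for all } g\in M \text{ and } |\gamma|<k .
\end{equation}

Call $g\in M$ \emph{good} if it lies in a $k$-chamber $C$ and $\lambda_C(g,\gamma)=0$ for $0<|\gamma|<k$. By assumption, almost all points of each $k$-chamber are good. For a good point $g\in C$, define
\[ E(g)=v^{\ip{\alpha}{g}}\lambda_C(g,\alpha), \]
and let $L$ be the linear form $2\ip{\alpha}{-}$. Our aim is to show that the error term $E$ vanishes at almost all points. Say that two $k$-chambers are \emph{linked} if they are equal or have a common facet not contained in $\alpha^\perp$. Linked chambers lie on the same side of $\alpha^\perp$.

\begin{lem}\label{lem:subadditive}
Let $C$ and $C'$ be linked. If $g$, $h$ and $g+h$ are good points of $C\cup C'$, then
\begin{equation}\label{eq:sub}
E(g+h)\leq E(g)+v^{L(g)}E(h).
\end{equation}
\end{lem}

\begin{proof}
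We may suppose that $g+h\in C$. If $C\neq C'$, let $\beta_0\in\N^J$ be the primitive vector such that $\beta_0^\perp$ contains the common facet. If $C=C'$, put $\beta_0=0$. In both cases $\alpha\notin\N\beta_0$.

We claim that every good $f\in C\cup C'$ satisfies
\begin{equation}\label{eq:transport}
\lambda_C(f,\alpha)=v^{-\ip{\alpha}{f}}E(f),\qquad \lambda_C(f,\gamma)=0\ \text{ if } |\gamma|<k \text{ and } \gamma\notin\N\beta_0 .
\end{equation}
For $f\in C$ this holds by definition. Otherwise choose generic points $\xi\in C$ and $\xi'\in C'$. As $f$ is good,
\[ \iota_{\xi'}(b_f)\equiv_kX^f+\sum_{|\gamma|=k}\lambda_{C'}(f,\gamma)X^{f+\hat\gamma}. \]
Applying $\iota_\xi\iota_{\xi'}^{-1}$ and using (S1) and (S3), we find
\[ \iota_{\xi}(b_f)\equiv_k\sum_{i\geq0}\kappa_iX^{f+i\hat\beta_0}+\sum_{|\gamma|=k}\lambda_{C'}(f,\gamma)X^{f+\hat\gamma}, \]
and \eqref{eq:transport} follows.

Now consider \eqref{eq:master} for the product $b_hb_g$. On the left, a term with $\beta$ and $\gamma$ both nonzero vanishes by \eqref{eq:transport}, since $\beta$ and $\gamma$ cannot both lie in $\N\beta_0$. On the right, the term with $\beta=0$ is $\lambda_C(g+h,\alpha)$, and all the others are nonnegative by \eqref{eq:lower} and the positivity of the basis. Hence
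\[ \lambda_C(g+h,\alpha)\leq v^{-\ip{\alpha}{h}}\lambda_C(g,\alpha)+v^{\ip{\alpha}{g}}\lambda_C(h,\alpha). \]
Multiplying by $v^{\ip{\alpha}{g+h}}$ gives \eqref{eq:sub}.
\end{proof}

The left-hand side of \eqref{eq:sub} is symmetric in $g$ and $h$, but the right-hand side is not. The next proposition, which is the heart of the argument, exploits this.

\begin{prop}\label{prop:slide}
Let $C$ and $C'$ be linked. Suppose that $E(g)=0$ for almost all $g$ in some nonempty open cone $U\subseteq C'$. Then $E(g)=0$ for almost all $g\in C$.
\end{prop}

\begin{proof}
The form $L$ has constant sign on $C\cup C'$. The only property of $E$ that we use is \eqref{eq:sub}, and substituting $v^{-1}$ for $v$ there replaces $L$ by $-L$. So we may assume that $L>0$ on $C\cup C'$.

\emph{Step 1: $E(g)\geq0$ for every good $g\in C$.} Let $h$ be a large multiple of a lattice point of $U$. Then $h$ and $g+h$ are good points of $U$ at which $E$ vanishes, and \eqref{eq:sub} reads $0\leq E(g)$.

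\emph{Step 2: a bound on the powers of $v$.} Let $\Sigma\subseteq C\cup\{0\}$ be a closed cone. We must show that $E$ vanishes at all but finitely many points of $\Sigma\cap M$. By compactness we may cover $\Sigma$ by finitely many smaller closed cones. So we may assume that $\Sigma\setminus\{0\}$ lies in the interior of a cone $\Sigma_1$ spanned by linearly independent lattice points $u_1,\ldots,u_r\in C$.

Choose $R>0$ so large that every point of
\[ S=\{g\in\Sigma_1\cap M\mid L(g)\geq R\} \]
is good, and replace the $u_i$ by multiples lying in $S$. The set $S$ is closed under addition. If $g=\sum_it_iu_i\in S$ and some $t_i\geq2$, then $g-u_i\in S$. Therefore every element of $S$ is a sum of elements of the finite set $S_0\subset S$ on which all $t_i<2$.

Choose $D>0$ such that, for each $g\in S_0$, we have $L(g)\leq D$ and all exponents of $v$ in $E(g)$ lie in $[-D,D]$. By Step~1, \eqref{eq:sub} and induction on the number of summands,
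\begin{equation}\label{eq:support}
\text{for } g\in S,\text{ all exponents of } v \text{ in } E(g) \text{ lie in } [-D,\,L(g)+D].
\end{equation}

\emph{Step 3: opening a gap.} Fix a good point $h\in U$ with $E(h)=0$ and $L(h)>3D$. All but finitely many $f\in\Sigma\cap M$ have the following two properties.
\begin{enumerate}[(i)]
\item $f$ is good and $f-h\in S$.
\item Whenever $f-h=g_1+g_2$ with $g_1,g_2\in S$, at least one of $g_1+h$ and $h+g_2$ is a good point of $C$.
\end{enumerate}
For (ii), note that $g+h$ is a good point of $C$ for all but finitely many $g\in S$, and only finitely many $f$ arise from two exceptional summands.

Let $f$ be such a point, and put $E(0)=0$. We claim that
\begin{equation}\label{eq:gap}
0\leq E(f)\leq E(g_1)+v^{L(g_1)+L(h)}E(g_2)
\end{equation}
whenever $f=g_1+h+g_2$ with $g_1,g_2\in S\cup\{0\}$. The first inequality is Step~1. If $g_1$ or $g_2$ is zero, the second is \eqref{eq:sub}. Otherwise it follows by applying \eqref{eq:sub} twice, to whichever of the bracketings $(g_1+h)+g_2$ and $g_1+(h+g_2)$ is allowed by (ii).

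By \eqref{eq:support} and \eqref{eq:gap}, no exponent of $v$ in $E(f)$ lies in the open interval
\[ \bigl(L(g_1)+D,\ L(g_1)+L(h)-D\bigr), \]
whose length exceeds $D$. When $g_1=0$ the left endpoint may be replaced by $-\infty$, and when $g_2=0$ the right endpoint may be replaced by $+\infty$.

\emph{Step 4: moving the gap.} Write $f-h=s_1+\cdots+s_N$ with $s_i\in S_0$, and take $g_1=s_1+\cdots+s_i$ for $i=0,1,\ldots,N$ in turn. At each step $L(g_1)$ increases by at most $D$, so consecutive intervals overlap. The first is unbounded below and the last is unbounded above, so together they cover $\R$. Hence $E(f)=0$.
\end{proof}

\subsection{The expansion in theta functions}\label{ss:main}

To apply Proposition~\ref{prop:slide} we need a starting point on each side of $\alpha^\perp$. This is provided by the following hypothesis.
\begin{enumerate}
\item[(H)] For every nonzero $\alpha\in\N^J$, each open half-space bounded by $\alpha^\perp$ contains a nonempty open cone at whose lattice points $b_g=\vartheta_g$.
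\end{enumerate}
By Theorem~\ref{thm:DM}, (H) holds if $(b_g)$ contains the cluster monomials of the initial seed and those of an opposite seed. It also holds if $(b_g)$ contains all cluster monomials and their degrees are not contained in a closed half-space. The latter condition on degrees is that of a large cluster complex, in the terminology of \cite{GHKK}.

\begin{thm}\label{thm:main}
Let $(b_g)$ be a positive pointed basis satisfying \textup{(H)}.
\begin{enumerate}[$(\rm a)$]
\item The basis is $k$-stable for every $k$, and every $b_g$ has coefficients in $\Pos$ in every chart.
\item For every $g\in M$ we have
\[ b_g=\sum_{\alpha\in\N^J}a(g,\alpha)\,\vartheta_{g+\hat\alpha}\qquad\text{with } a(g,0)=1 \text{ and } a(g,\alpha)\in\Pos. \]
\item If $C$ is any $|\alpha|$-chamber whose closure contains $g+\hat\alpha$, then
\[ a(g,\alpha)=v^{-\ip{\alpha}{h}}\mu(g,h;\alpha)\qquad\text{for almost all } h\in C. \]
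\end{enumerate}
If $b_g$ is a Laurent polynomial, then the sum in \textup{(b)} is finite.
\end{thm}

\begin{proof}
Every pointed basis is $0$-stable. Assume that $(b_g)$ is $(k-1)$-stable, let $|\alpha|=k$ and choose one side of $\alpha^\perp$. Take the cone provided by (H) on that side and shrink it to an open cone $U$ inside a $k$-chamber $C'$. For almost all $g\in U$ we have $g+\hat\alpha\in C'$, and then $\lambda_{C'}(g,\alpha)=0$ by (S4), since $b_g=\vartheta_g$.

Let $C$ be any $k$-chamber on the same side. A general line segment from $C'$ to $C$ avoids $\alpha^\perp$ and crosses the other hyperplanes one at a time, so it passes through a chain of linked chambers. Applying Proposition~\ref{prop:slide} along this chain shows that $\lambda_C(g,\alpha)=0$ for almost all $g\in C$. Thus the basis is $k$-stable. The rest of (a) follows from Lemma~\ref{lem:stable}.

Next, define the $a(g,\alpha)\in\K$ by the expansion in (b), and let $C$ be as in (c). Apply $\iota_\xi$ for a generic $\xi\in C$ and take the coefficient of $X^{g+\hat\alpha}$. By (S4) only $\vartheta_{g+\hat\alpha}$ contributes, so $a(g,\alpha)=\lambda_C(g,\alpha)$. Now Lemma~\ref{lem:stable} gives both (b) and (c).

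Finally, the theta functions have nonnegative coefficients, so $X^{g+\hat\alpha}$ occurs in $b_g$ whenever $a(g,\alpha)\neq0$. This proves the last assertion.
\end{proof}

\begin{cor}\label{cor:least}
Suppose that the degrees of the cluster monomials are not contained in a closed half-space. Among the positive pointed bases containing the cluster monomials, there is exactly one in which all the others expand with coefficients in $\Pos$, namely the theta basis.
\end{cor}

\begin{proof}
The theta basis has this property by Theorems~\ref{thm:DM} and \ref{thm:main}. If a second basis had it too, the unitriangular transition matrix between the two and its inverse would both be nonnegative. This forces the matrix to be the identity.
\end{proof}

\begin{remark}
Lemma~\ref{lem:stable} recovers every automorphism $\iota_\xi$, and not only the theta functions, from the structure constants of $(b_g)$. Note also that the proof of (a)--(c) uses nothing about the charts beyond (S1)--(S4). It therefore applies to any consistent quantum scattering diagram with walls of the form described, including skew-symmetrizable ones, whenever (H) can be checked. We make no claim about positive bases of commutative cluster algebras that have no positive quantization.
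\end{remark}

\section{A positive expansion of the dual canonical basis}\label{s:dcb}

The bases met in Lie theory are not usually presented as pointed bases, and their frozen variables are not inverted. The following proposition deals with both points. From now on we do not distinguish between basis elements that differ by a power of $v$.

\begin{prop}\label{prop:pointed}
Give $\T$ a grading in which every $X^g$ is homogeneous, and let $A\subseteq\T$ be a graded subalgebra with finite-dimensional components. Let $\BB$ be a $\K$-basis of $A$ such that
\begin{enumerate}[$(\rm a)$]
\item $\BB$ has structure constants in $\Pos$ and is stable under multiplication by the frozen variables,
\item $\BB$ contains the monomials with nonnegative exponents in the variables of the initial seed, and likewise those of an opposite seed, and
\item $A$ has a basis of homogeneous pointed elements of distinct degrees, each of which is a product of elements of $\BB$.
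\end{enumerate}
Then the elements of $\BB$ are homogeneous and pointed, and their products with the Laurent monomials in the frozen variables form a positive pointed basis satisfying \textup{(H)}.
\end{prop}

\begin{proof}
Let $b\in\BB$. If all coordinates of $h$ are large, then $bX^h$ is a combination of the basis elements $X^g$ with $g\in\N^r$. So by (a) the Laurent coefficients of $b$ lie in $\Pos$.

Suppose that a product $P$ of elements of $\BB$ is pointed of degree $g$. It is a nonnegative combination of elements of $\BB$, and no Laurent monomial can cancel in this combination. Hence exactly one of these elements involves $X^g$, and after rescaling by a power of $v$ it is pointed of degree $g$. It is homogeneous if $P$ is. Applying this to the products in (c), we find in each component of $A$ as many elements of $\BB$ as its dimension. These must exhaust $\BB$, so the elements of $\BB$ are homogeneous and pointed, with distinct degrees. The same argument shows that the set of degrees is closed under addition.

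Now multiply by the frozen Laurent monomials. If two of the resulting elements have the same degree, then a further frozen monomial moves both into $\BB$, so they are equal. By (b), their degrees include the lattice points of the initial and opposite cones, and hence all of $M$. Positivity is inherited from $\BB$, because frozen variables commute with pointed elements up to powers of $v$, and (H) follows from (b).
\end{proof}

Let $\mathfrak g$ be a symmetric Kac--Moody algebra, let $w=s_{i_1}\cdots s_{i_r}$ be a reduced expression in its Weyl group, and let $A_q(\mathfrak n(w))$ be the corresponding quantum unipotent subgroup over $\K$, with $q=v^2$. It is graded by the root lattice, with finite-dimensional components. Put $w_t=s_{i_1}\cdots s_{i_t}$. Let $t^-$ be the previous position carrying the letter $i_t$, or $0$ if there is none, and let $t^{\max}$ be the last such position. For $s<t$ with $s=0$ or $i_s=i_t$, let $D(s,t)$ be the unipotent quantum minor attached to the weights $w_s\varpi_{i_t}$ and $w_t\varpi_{i_t}$. We use the following known results.
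\begin{enumerate}[(U1)]
\item $A_q(\mathfrak n(w))$ is a skew-symmetric quantum cluster algebra, with frozen variables not inverted, whose initial variables are the $D(0,t)$. The index $t$ is frozen when $t=t^{\max}$. All the $D(s,t)$ are cluster variables, and the $D(s,s^{\max})$ for mutable $s$ form a seed together with the frozen variables. The ordered monomials in the $D(t^-,t)$ form a basis (\cite[Section~13]{GLS1},\cite{GLS2}).
\item For the appropriate sign of $\tilde B$, the degree of $D(s,t)$ is $e_t-e_s$, where $e_0=0$ (see \cite[Section~3]{KK}). In particular, the seed just described is opposite.
\item The dual canonical basis has structure constants in $\N[q^{\pm1}]$ (\cite{Lusztig}), is stable under multiplication by the frozen variables (\cite{Kimura}) and contains the cluster monomials that lie in $A_q(\mathfrak n(w))$ (\cite{KKKO}).
\end{enumerate}
We are free to choose the sign in (U2), since replacing $(v,\Lambda,\tilde B)$ by $(v^{-1},-\Lambda,-\tilde B)$ changes neither the algebra nor the meaning of positivity.

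Recall also that the dual canonical basis consists of the classes of the self-dual simple modules in a category $\mathcal C_w$ of graded modules over quiver Hecke algebras in characteristic zero, the product being induced by convolution $\circ$ (\cite{VV},\cite{KKKO}). We write $S(g)$ for the simple module whose class has degree $g$.

\begin{thm}\label{thm:dcb}
Every element of the dual canonical basis of $A_q(\mathfrak n(w))$ is a finite combination of quantum theta functions with coefficients in $\Pos$. Up to a power of $v$, the coefficient of $\vartheta_f$ in the class of $S(g)$ is the graded composition multiplicity
\[ [\,S(g)\circ S(h):S(f+h)\,]_q \]
for suitable $h$.
\end{thm}

\begin{proof}
Conditions (a) and (b) of Proposition~\ref{prop:pointed} hold by (U2) and (U3). Condition (c) holds for the ordered monomials in the $D(t^-,t)$, since the vectors $e_t-e_{t^-}$ are linearly independent. So Theorem~\ref{thm:main} applies. For $f=g+\hat\alpha$, choose $h$ as in Theorem~\ref{thm:main}(c), and add to it the degree of a frozen monomial so that $b_h$ and $b_{f+h}$ lie in $A_q(\mathfrak n(w))$. This does not change $\mu(g,h;\alpha)$, which is then the stated multiplicity up to a power of $v$. For $f$ not of this form, both sides vanish.
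\end{proof}

\begin{remark}
The proof applies to any basis with the properties listed in (U3). These are also known for the classes of simple modules in positive characteristic (\cite{McNamara},\cite{KKOP}). So $\vartheta_g$ is a lower bound for the class of $S(g)$ that is uniform in the characteristic.
\end{remark}

The Kronecker quiver gives a small example. Take $r=2$ and $J=\{1,2\}$, with $\hat e_1=(0,-2)$, $\hat e_2=(2,0)$ and $\Lambda(e_1,e_2)=1$. The only degrees not attained by cluster monomials are the positive multiples of $\delta=(-1,1)$. Put
\[ z=X^{(-1,1)}+X^{(-1,-1)}+X^{(1,-1)}. \]
In degrees $\delta$, $2\delta$ and $3\delta$ the theta functions are $z$, $z^2-2$ and $z^3-3z$. The elements corresponding to the dual canonical basis are $z$, $z^2-1$ and $z^3-2z$ (see \cite[Section~3]{Qin}), that is, $\vartheta_\delta$, $\vartheta_{2\delta}+\vartheta_0$ and $\vartheta_{3\delta}+\vartheta_\delta$. Theorem~\ref{thm:main} says that no positive pointed basis containing the cluster monomials can subtract more from the powers of $z$ than the theta basis does.

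\section{A dihedral action on the quantum theta basis}\label{s:grass}

Let $2\leq m\leq n-2$. In this section we set $q=v^{2m}$ and $p=v^4$, so that $p^m=q^2$, as required in \cite{LL} and \cite{AG}. This only rescales the form $\Lambda$. The algebra $\OG$ is generated by the quantum minors $[I]$, for $I$ an $m$-subset of $\{1,\ldots,n\}$, and it is $\Z^n$-graded by content. We write $[M_1],\ldots,[M_n]$ for the minors whose index sets are cyclic intervals, with $M_1=\{1,\ldots,m\}$. These are normal elements.

\subsection{Admissible bases}

\begin{defn}
A $\K$-basis $\BB$ of $\OG$, considered up to powers of $v$, is \emph{admissible} if
\begin{enumerate}[({A}1)]
\item its structure constants lie in $\Pos$,
\item it contains every product of pairwise quasi-commuting quantum minors, and
\item it is stable under left and right multiplication by each $[M_i]$.
\end{enumerate}
\end{defn}

We recall the cluster structure. By \cite{GL}, $\OG$ is a graded skew-symmetric quantum cluster algebra quantizing that of Scott (\cite{Scott2}). The quantum minors are cluster variables and the $[M_i]$ are the frozen ones. Two minors quasi-commute exactly when their index sets are weakly separated, a relation that is invariant under $c$ and $w_0$ (\cite{LZ},\cite{Scott1}). Every weakly separated family is contained in a cluster (\cite{OPS}).

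By dehomogenisation (\cite{KLR}), the algebra $A=\OG[[M_1]^{-1}]$ is a skew-Laurent extension, by $[M_1]$, of the quantum matrix algebra generated by the elements
\[ x_{ij}=[M_1\cup\{m+j\}\setminus\{m+1-i\}]\,[M_1]^{-1}\qquad(1\leq i\leq m,\ 1\leq j\leq n-m). \]
Every quantum minor of $(x_{ij})$ has the form $[I][M_1]^{-1}$. The quantum matrix algebra is one of the algebras $A_q(\mathfrak n(w))$, in which the $D(t^-,t)$ are the $x_{ij}$ and the $D(s,t)$ are the minors on consecutive rows and columns. As in \cite{GL}, we obtain an initial seed for $\OG$ by multiplying the $D(0,t)$ by $[M_1]$ and adjoining $[M_1]$ as a further frozen variable. This adds one frozen row to $\tilde B$, so (U2) remains true modulo the new coordinate. In particular, the initial seed and an opposite seed both consist of quantum minors.

The dual canonical basis of $\OG$ is admissible. Indeed, dehomogenisation takes its elements to dual canonical basis elements of the quantum matrix algebra, and we may apply (U3). The theta functions give a second example.

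\begin{lem}\label{lem:thetaG}
There is a subset $\Xi\subset M$ such that $\mathbf\Theta=\{\vartheta_g\mid g\in\Xi\}$ is an admissible basis of $\OG$.
\end{lem}

\begin{proof}
By \cite[Theorem~4.12]{SW}, the classical theta functions indexed by some set $\Xi$ form a basis of $\mathcal O(G(m,n))$. (This holds for either sign of $\tilde B$, as the automorphism induced by $w_0$ exchanges the two conventions.) By Theorem~\ref{thm:DM}, a Laurent coefficient or structure constant of the quantum theta functions vanishes exactly when its value at $v=1$ does. So the $\vartheta_g$ with $g\in\Xi$ span a subalgebra of $\T$. It contains the quantum minors, and hence $\OG$. Both algebras have the Hilbert series of $\mathcal O(G(m,n))$, the second by \cite{KLR}, so they are equal.

Properties (A1) and (A2) follow from Theorem~\ref{thm:DM}. For (A3), a frozen variable is fixed by every $\iota_\xi$ and translation by its degree preserves every $k$-chamber. So multiplication by it preserves property (S4), and this property determines $\vartheta_g$ among pointed elements of degree $g$, as in the proof of Theorem~\ref{thm:main}.
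\end{proof}

\begin{thm}\label{thm:grass}
Every element of every admissible basis of $\OG$ is homogeneous and is a combination of elements of $\mathbf\Theta$ with coefficients in $\Pos$. No other admissible basis can take the place of $\mathbf\Theta$ in this statement.
\end{thm}

\begin{proof}
Let $\BB$ be admissible and let $b\in\BB$. By normality, $[M_1]b=b'[M_1]$ for some $b'\in\OG$. Expanding $b'$ in $\BB$ and using (A3) shows that $b'\in\BB$. The same holds with the sides exchanged, so conjugation by $[M_1]$ permutes $\BB$. It follows that the elements $b[M_1]^{-k}$, for $b\in\BB$ and $k\geq0$, form a basis of $A$ satisfying condition (a) of Proposition~\ref{prop:pointed}.

Condition (b) follows from (A2), since the initial and opposite seeds consist of pairwise quasi-commuting minors. For (c), take the ordered monomials in the $x_{ij}$ multiplied by powers of $[M_1]$. These form a basis of $A$, finitely many of them have any given content, and their degrees are distinct by (U2). So $b$ is homogeneous, and by Theorem~\ref{thm:main} it is a nonnegative combination of theta functions. These belong to $\mathbf\Theta$ by Lemma~\ref{lem:thetaG}.

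A second admissible basis with the same property would have the same $\Pos$-span as $\mathbf\Theta$. But a basis is determined, up to powers of $v$, as the set of nonzero elements of this span that are not sums of two nonzero elements of it.
\end{proof}

\subsection{Quantum rotations and reflections}

Launois and Lenagan (\cite[Theorem~5.9]{LL}) constructed an isomorphism from a twist of $\OG$, by a cocycle $\Gamma$ whose values are powers of $p$, to $\OG$ itself. Its underlying linear map $\rho$ is a bijection of $\OG$ that permutes the homogeneous components and satisfies
\[ \rho(a)\rho(b)=\Gamma(a,b)\rho(ab),\qquad \rho([I])\in q^{\Z}[c(I)] \]
for homogeneous $a$ and $b$. Allman and Grabowski (\cite[Section~2.4]{AG}) constructed an anti-automorphism $\Omega_0$ with $\Omega_0([I])=[w_0(I)]$. The objects of their dihedral groupoid are cocycle twists of $\OG$, all having the same underlying vector space. As linear maps, its arrows are composites of $\rho^{\pm1}$ and $\Omega_0$.

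\begin{thm}\label{thm:dihedral}
Every arrow of the dihedral groupoid permutes $\mathbf\Theta$, up to powers of $v$.
\end{thm}

\begin{proof}
Let $\varphi$ be one of $\rho$, $\rho^{-1}$ and $\Omega_0=\Omega_0^{-1}$. On homogeneous elements, $\varphi$ preserves or reverses products up to powers of $v$. It permutes the quantum minors up to powers of $v$, preserving weak separation and the set of the $[M_i]$. Hence $\varphi(\mathbf\Theta)$ is admissible. By Theorem~\ref{thm:grass}, $\varphi$ maps the $\Pos$-span of $\mathbf\Theta$ into itself, and so does $\varphi^{-1}$. Therefore $\varphi$ permutes the indecomposable elements of this span.
\end{proof}

\section{A dihedral action on the classical theta basis}\label{s:classical}

Finally we set $v=1$. By Theorem~\ref{thm:dihedral}, the maps $\rho$ and $\Omega_0$ preserve the $\Z[v^{\pm1}]$-span of $\mathbf\Theta$. They specialise to the automorphisms $[I]\mapsto[c(I)]$ and $[I]\mapsto[w_0(I)]$ of $\mathcal O(G(m,n))$, which are the symmetries of the totally nonnegative Grassmannian described in \cite[Section~5]{AG}. So the whole dihedral group permutes the classical theta basis.

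These automorphisms are known to permute the classical dual canonical basis $(b_g)_{g\in\Xi}$ as well. When that basis is labelled by rectangular semistandard tableaux, they act by promotion and evacuation (see \cite{Rhoades},\cite{Hopkins}). The two actions agree.

\begin{cor}
Let $\varphi$ belong to the dihedral group and suppose that $\varphi(b_g)=b_{\pi(g)}$ for all $g\in\Xi$. Then $\varphi(\vartheta_g)=\vartheta_{\pi(g)}$ for all $g\in\Xi$.
\end{cor}

\begin{proof}
Write $\varphi(\vartheta_g)=\vartheta_{\pi'(g)}$. Since $\vartheta_g$ occurs in $b_g$, the function $\vartheta_{\pi'(g)}$ occurs in $b_{\pi(g)}$, and so $\pi'(g)=\pi(g)+\tilde B\alpha_g$ for some $\alpha_g\in\N^J$. Sum this equation over the finitely many $g$ of a given Pl\"ucker degree. Both $\pi$ and $\pi'$ permute these, so $\tilde B(\sum_g\alpha_g)=0$. As $\tilde B$ is injective, every $\alpha_g$ is zero.
\end{proof}

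In particular $w_0$ acts on the theta basis by evacuation, which answers the question of Hopkins mentioned in the introduction.

\end{document}
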